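\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\lab}{\mathrm{label}}
\newcommand{\typ}{\mathrm{type}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
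\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Products of two primes of the form $n^2-Dh^2$]{Products of two primes of the form $n^2-Dh^2$ for almost all $h$ in a progression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be an integer which is not a square. We show that there is an integer $q\geq 1$ such that, for all multiples $h$ of $q$ outside a set of density zero, the polynomial $n^2-Dh^2$ takes infinitely many values which are products of exactly two primes of comparable size. The theorems of Iwaniec (1978) and Lemke Oliver (2012) give values with at most two prime factors, but do not decide between one and two. The corresponding statement for $D=1$ would be de Polignac's conjecture for almost all multiples of a fixed integer. The proof applies the Maynard-Tao sieve to binary quadratic forms of fixed discriminant. Upper bounds for prime pairs and for long prime tuples show that the primes found by the sieve behave like a set of positive density, and we show that such a set realizes almost every determinant.
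\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

An irreducible quadratic polynomial with positive leading coefficient and no fixed prime divisor is expected to take infinitely many prime values, and also infinitely many values which are products of exactly two primes. Iwaniec \cite{Iw} proved that $n^2+1$ has at most two prime factors infinitely often, and Lemke Oliver \cite{LO} extended this to all such polynomials. Because of the parity problem these proofs do not tell us which of the two alternatives occurs. As Sofos \cite{So} has recently pointed out, there is no irreducible polynomial of degree at least two which is known to represent infinitely many products of exactly two primes.

More is known if the polynomial varies with the size of its values. Sofos \cite{So} shows that almost all polynomials satisfying the necessary conditions represent a product of two primes. Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} find the expected order of primes $n^2+h\leq X$ for almost all $h\leq X^{2/5}$. In results of this kind the exceptional set depends on $X$, so they do not give infinitely many values of any one polynomial.

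It is useful to compare with the reducible polynomial $n^2-h^2$. It is infinitely often a product of two primes exactly when $2h$ is infinitely often a difference of two primes. By the work of Zhang \cite{Zh}, and of Maynard \cite{May} and Tao, this holds for some $h$. Li and Ma \cite{LM}, using a sieve result of Merikoski \cite{Me}, have shown that such differences have lower density at least $1/6$. It is not known whether they include almost all multiples of some fixed integer. Our main result is that the analogous statement is true for irreducible polynomials.

\begin{theorem}\label{main}
Let $D$ be an integer which is not a square. Let $\EE$ be the set of positive integers $h$ for which the equation
\begin{align}\label{eq}
n^2-Dh^2=pp', \qquad p<p'<5p,
\end{align}
has only finitely many solutions in integers $n$ and primes $p,p'$. Then there is an integer $q\geq 1$ such that
\begin{align*}
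|\{h\leq H:\ qh\in\EE\}|=o(H), \qquad H\to\infty.
\end{align*}
\end{theorem}

The proof is completed in Section \ref{mainsec}. Taking $D=-1$, we see that there is a positive integer $d$ such that for almost all $h$ the polynomial $n^2+dh^2$ is infinitely often a product of exactly two primes. This case also has a geometric meaning.

\begin{cor}\label{gauss}
There is an integer $q\geq 1$ such that, for almost all positive multiples $h$ of $q$, infinitely many pairs of Gaussian primes $\pi,\pi'$ with $|\pi|<|\pi'|<\sqrt5\,|\pi|$ span a parallelogram of area exactly $h$.
\end{cor}

The lines through two such primes meet at an angle $\ll_h|\pi|^{-2}$, which is the smallest order possible for non-parallel lattice vectors of comparable length.

\begin{remark}
The integer $q$ is ineffective, and we cannot name a particular $h\notin\EE$. In particular the question for $n^2+1$ remains open. We expect that removing $q$ needs more than sieve methods. For example, our estimates do not exclude that the Gaussian primes in a very thin sector are all congruent modulo $2$, which would make all the areas in Corollary \ref{gauss} even.
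\end{remark}

\begin{remark}
The identity $(5n+2)^2+1=5(5n^2+4n+1)$ and \cite{LO} show that at least one of $n^2+1$ and $5n^2+4n+1$ is infinitely often a product of two primes. The condition $p'<5p$ in \eqref{eq} rules out solutions which come in this way from a fixed prime factor.
\end{remark}

\subsection{Proof of Corollary \ref{gauss}}
If $n^2+h^2=pp'$ with $p\neq p'$, then unique factorization in $\Z[i]$ gives $n+ih=\pi\overline{\pi'}$ with $|\pi|^2=p$ and $|\pi'|^2=p'$. The area spanned by $\pi$ and $\pi'$ is $|\Im(\pi\overline{\pi'})|=h$. \qed

\subsection{Outline of the proof of Theorem \ref{main}}
Let $\QQ$ be the set of integral forms
\begin{align*}
Q(x,y)=Ax^2+2Bxy+Cy^2, \qquad B^2-AC=D,
\end{align*}
and write $Q(v,v')$ for the associated symmetric bilinear form on $\Z^2$. Then
\begin{align}\label{gram}
Q(v)Q(v')=Q(v,v')^2-D\det(v,v')^2.
\end{align}
We fix vectors $v_1,\dots,v_K$ and let $Q$ vary. If $Q(v_i)$ and $Q(v_j)$ are primes of comparable size for infinitely many $Q$, then $|\det(v_i,v_j)|\notin\EE$.

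To run the Maynard-Tao sieve over $\QQ$, we need the roots of $B^2\equiv D \pmod p$ to be equidistributed with a power saving. Equidistribution was proved by Duke, Friedlander and Iwaniec \cite{DFI} and by T\'oth \cite{To}, but their Type I estimates stop just short of level $X^{1/2}$, and they do not obtain a power saving. In Section \ref{rootsec} we pass this level. We start from the parametrization of roots used by Hooley \cite{Ho}, and combine a Farey dissection with H\"older's inequality in the manner of Burgess \cite{Bu} and Karatsuba \cite{Ka}. Section \ref{countsec} converts this into counts of forms.

In Section \ref{maysec} the sieve produces a random set $S$ of indices, among which no determinant lies in $\EE$. We also show that $S$ contains any $k$ given indices at most $(Ck)^k$ times as often as a random set of the same density. Upper bounds for prime pairs were used in this way, to show that the primes found by the sieve are spread out, by Banks, Freiberg and Maynard \cite{BFM}, Merikoski \cite{Me}, and Tao and Ziegler \cite{TZ}. For pairs the argument leads to a positive proportion of differences.

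To reach almost all determinants we need three further steps.
\begin{enumerate}
\item The bound for pairs shows that $S$ has a density function $F$ which is bounded in $L^2$. The bound for large $k$ shows that $F$, like $S$, nearly avoids $\EE$. Indeed, avoiding $\EE$ by accident has probability $e^{-ck^2}$, which outweighs $(Ck)^k$.
\item The determinant is bilinear. We use this in Section \ref{mixsec} to show that $F$ can avoid a set of determinants of positive density only if it is biased in residue classes or in intervals. This step has no counterpart for differences.
\item If the theorem fails, then such a bias occurs at arbitrarily many nested scales. We choose the $v_i$ along a random tree which sees all of these scales, and find that the biases add up to more than the $L^2$ bound allows. The selection of a good scale is an energy increment, similar in spirit to the entropy decrement of Tao \cite{Ta}.
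\end{enumerate}

\subsection{Notations}
The integer $D$ is fixed. Implied constants may depend on $D$, and on an arbitrarily small $\epsilon>0$ where it appears. The letter $p$ denotes a prime, $\tau$ is the divisor function, and $\chi=(4D/\cdot)$ is a non-principal character modulo $4|D|$. We call $p$ \emph{split} if $\chi(p)=1$. We write $e(x)=e^{2\pi ix}$ and $e_q(x)=e(x/q)$, and $\overline{a}$ is the inverse of $a$ to the modulus in question. The notation $a\sim A$ means $A<a\leq 2A$.

We identify a form with the point $(A,B,C)$, and a pair of vectors with the matrix having them as columns. We use $\E$ for averages and expectations and $\Prob$ for probabilities. Other letters are local to the section in which they are defined.

\section{Roots of quadratic congruences to prime moduli}\label{rootsec}

The aim of this section is the following estimate. We have made no attempt to optimize the exponent.

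\begin{prop}\label{roots}
Let $\delta=10^{-8}$. Let $d\leq X^\delta$ be a positive multiple of $2D$, let $\alpha,\beta$ be residues modulo $d$ with $(\alpha,d)=1$, and let $0<|h|\leq X^\delta$. Put
\begin{align*}
S(n):=1_{n\equiv\alpha\,(d)}\sum_{\substack{B\ (nd)\\ B^2\equiv D\,(n),\ B\equiv\beta\,(d)}}e_{nd}(hB).
\end{align*}
Then for $X<X'\leq 2X$ we have $\sum_{X<n\leq X'}\Lambda(n)S(n)\ll X^{1-\delta}$.
\end{prop}

We begin with a classical parametrization. Let $\CC$ be the set of primitive vectors $(x,y)$ with $0\leq y<x$.

\begin{lemma}\label{param}
There is a finite list of forms $Q_j\in\QQ$, each positive on the non-zero real vectors with $0\leq y\leq x$, with the following property. Every $(A,B,C)\in\QQ$ with $A>0$ equals $(Q_j(w),Q_j(w,w''),Q_j(w''))$ for exactly one triple $(j,w,w'')$ with $w\in\CC$, $w''\in\Z^2$ and $\det(w,w'')=1$.
\end{lemma}

\begin{proof}
The set $\QQ$ consists of finitely many $\SL_2(\Z)$-classes. The forms with $A>0$ in the class of $Q$ correspond to the bases $(w,w'')$ of determinant one with $Q(w)>0$, taken modulo the proper automorphs of $Q$. These form a finite group of rotations if $D<0$, and a group $\{\pm1\}\times\Z$ if $D>0$. In both cases they act freely on $\{Q>0\}$. If this set is non-empty, there is a fundamental domain which is a half-open cone with rational edges inside $\{Q>0\}$. Cut it into half-open cones spanned by bases of $\Z^2$, and move each piece to $0\leq y<x$ by an element of $\SL_2(\Z)$.
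\end{proof}

For $w=(x,y)\in\CC$ let $w'=(x',y')$ be the vector with $xy'-x'y=1$ and $0<x'\leq x$. The vectors $w''$ in Lemma \ref{param} are then $w'+kw$ with $k\in\Z$. In the next two lemmata $Q$ is one of the $Q_j$. We have $Q(w)\asymp x^2$ and $w'=(x'/x)w+(0,1/x)$, so that
\begin{align}\label{rho}
\varrho(w):=\frac{Q(w,w')}{Q(w)}=\frac{x'}{x}+O(x^{-2})\ll1.
\end{align}
Let $\RR=\{w\in\CC:\ Q(w)\in I\}$, where $I\subseteq[1,M]$ is any interval. Note that $|\RR|\ll M$.

\begin{lemma}\label{small}\emph{\textbf{(Small moduli).}}
Let $h\neq0$, and let $\Psi$ be a function on $\SL_2(\Z/N\Z)$ with $|\Psi|\leq1$. Then
\begin{align*}
\sum_{w\in\RR}\ \sum_{k\ (N)}\Psi(w,w'+kw)\,e_N\big(h(\varrho(w)+k)\big)\ll|h|N^2M^{24/25}.
\end{align*}
\end{lemma}

\begin{proof}
Write $w'+kw=(x'',y'')$. By \eqref{rho} we may replace the phase by $e_{Nx}(hx'')$ at a total cost $O(|h|\log 2M)$. Fix $x\ll M^{1/2}$. Then $y$ runs over at most two intervals in $[0,x)$, and $x''$ runs over the classes modulo $Nx$ with $x''y\equiv-1\ (x)$. Write $x=x_1x_2$ with $x_1\mid N^\infty$ and $(x_2,N)=1$.

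The number of $x$ with $x_1>M^{1/10}$ is
\begin{align*}
\ll M^{1/2-1/20}\prod_{p\mid N}(1-p^{-1/2})^{-1}\ll NM^{9/20},
\end{align*}
and each of them contributes $O(NM^{1/2})$.

For the other $x$, fix $y$ and $x''$ modulo $Nx_1$. This determines $y''=(1+x''y)/x$ modulo $N$, and hence the value of $\Psi$. The phase becomes a constant multiple of $e_{x_2}(-h\overline{Nx_1y})$. By completion and Weil's bound for Kloosterman sums, the sum over $y$ is $\ll|h|^{1/2}x^{1/2+\epsilon}$. These $x$ therefore contribute $\ll|h|N^2M^{1/2+1/5+1/4+\epsilon}$.
\end{proof}

\begin{lemma}\label{large}\emph{\textbf{(Large moduli).}}
Let $q$ be square-free with $(q,2D)=1$, and let $M\geq q^{4/5}$. Suppose that $Q\equiv\ell\ell^*\ (q)$ for linear forms $\ell,\ell^*$. Let $\Psi$ be a function on $\SL_2(\Z/d\Z)$ with $|\Psi|\leq1$. Then for any integer $h$
\begin{align*}
\sum_{\substack{w\in\RR\\(\ell(w),q)=1}}\Psi(w,w')\,e_q\big(h\ell(w')\overline{\ell(w)}\big)\ll d^4(h,q)M^{1+\epsilon}q^{-1/900}.
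\end{align*}
\end{lemma}

\begin{proof}
We may assume that $q$ is large. Put $P=\lfloor q^{3/10}\rfloor$ and $Z=q^{1/900}$. By an \emph{arc} we mean a matrix $U=(u_1,u_2)\in\SL_2(\Z)$ with $u_i=(x_i,y_i)$, where $y_1/x_1<y_2/x_2$ are neighbours in the Farey sequence of order $P$. There are $O(P^2)$ arcs.

Apart from $O(P^2)$ vectors, each $w\in\RR$ is uniquely of the form $ru_1+su_2$ for an arc $U$ and coprime $r,s\geq1$. Here $r\ll M^{1/2}/x_1$ and $s\ll M^{1/2}/x_2$. If $rs'-r's=1$ and $0\leq r'<r$, then $0<s'\leq s$, and hence $w'=r'u_1+s'u_2$.

We have $\max(x_1,x_2)>P/2$, and a denominator $x$ occurs in at most $2x$ arcs. Thus the arcs with $\min(x_1,x_2)\leq P/Z$ account for $\ll M\sum(x_1x_2)^{-1}\ll M/Z$ vectors, and we discard them. On the remaining arcs $r,s\leq R$, where $R\asymp M^{1/2}Z/P$ and $R\geq q^{1/10}$.

To each arc we attach the point $z(U)=(\ell(u_1):\ell(u_2))$ of $\PP^1(\Z/q\Z)$. We claim that
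\begin{align}\label{mult}
|\{U:\ z(U)=z\}|\ll q^{1/15}\qquad\text{for every }z.
\end{align}
By Lemma \ref{param} the forms $Q\circ U$ are distinct points of $\QQ\subseteq\Z^3$, and they have size $O(q^{3/5})$. Suppose that $z(U)=z(U')$, and put $L=\ell\circ U$. Then $\ell\circ U'\equiv\lambda L\ (q)$ for a unit $\lambda$. The determinant of the pair $(\ell\circ U,\ell^*\circ U)$ does not depend on $U$, so $\lambda\,\ell^*\circ U'-\ell^*\circ U$ is a multiple of $L$ modulo $q$. Hence $Q\circ U'-Q\circ U$ is a multiple of $L^2$ modulo $q$.

It follows that the determinant of any three differences of our points is divisible by $q^2$. It is $O(q^{9/5})$, so it vanishes, and the points are coplanar. Also, the cross product of any two differences is divisible by $q$. The quadric $B^2-AC=D$ contains no rational line, since $D$ is not a square. So if there are at least three points, then they lie on a non-degenerate conic, and any three of them span a triangle of area at least $q/2$.

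We now use Jarn\'ik's argument \cite{Ja}. If $n\geq3$ of the points lie on one branch of the conic, they form a convex polygon of perimeter $O(q^{3/5})$. At some vertex the exterior angle is $O(1/n)$ and both sides have length $O(q^{3/5}/n)$. This gives $q\ll q^{6/5}/n^3$, and \eqref{mult} follows.

Fix $U$ modulo $d$, so that $\Psi(w,w')$ depends only on $(r,s)$, and fix $s$. The condition $Q(w)\in I$ restricts $r$ to at most two intervals. We detect these by additive characters, at the cost of a factor $O(\log R)$. It remains to bound $\sum_U|G(z(U))|$, where
\begin{align*}
G(z_1:z_2)=\sum_{\substack{r\leq R,\ (r,s)=1\\(rz_1+sz_2,q)=1}}c_r\,e_q\big(h(r'z_1+s'z_2)\overline{(rz_1+sz_2)}\big)
\end{align*}
and the coefficients $|c_r|\leq1$ do not depend on $U$.

Expand $\sum_z|G(z)|^{10}$ as a sum over $r_1,\dots,r_{10}$. The $O(R^5)$ tuples in which every entry is repeated contribute $O(q^{1+\epsilon}R^5)$. In the other tuples some entry, say $r_1$, differs from all the rest. The sum over $z$ factors into sums over $\PP^1(\FF_p)$ for $p\mid q$. If $p\nmid hs\prod_{j>1}(r_1-r_j)$, then the phase is a rational function of bounded degree with a simple pole at $(s:-r_1)$, and the sum is $O(p^{1/2})$ by Weil's bound \cite{We}. Using the trivial bound at the other primes, we get
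\begin{align*}
\sum_z|G(z)|^{10}\ll q^{1+\epsilon}R^5+q^{1/2+\epsilon}(hs,q)R^{10}\ll q^{1/2+\epsilon}(hs,q)R^{10}.
\end{align*}
By H\"older's inequality and \eqref{mult},
\begin{align*}
\sum_U|G(z(U))|\ll P^2R\,(hs,q)\big(q^{1/15+1/2+\epsilon}P^{-2}\big)^{1/10}\ll P^2R\,(hs,q)\,q^{-1/300+\epsilon}.
\end{align*}
Summing over $s\leq R$ and over the classes modulo $d$ gives $O(d^4(h,q)M^{1+\epsilon}Z^2q^{-1/300})$.
\end{proof}

\emph{Proof of Proposition \ref{roots}.}
Put $\kappa=10^{-7}$. We have $S(am)=0$ unless $(a,d)=1$, which we assume from now on. Apply Lemma \ref{param} to the forms $(m,B,C)$. The congruence $B^2\equiv D\ (am)$ means that $a\mid C$. Therefore $S(am)$ is the sum over $Q=Q_j$ of
\begin{align}\label{Sam}
\sum_{\substack{w\in\CC\\Q(w)=m}}\ \sum_{k\ (ad)}\Psi_a(w,w'+kw)\,e_{ad}\big(h(\varrho(w)+k)\big),
\end{align}
where $\Psi_a(w,w'')$ is the indicator function of the conditions
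\begin{align*}
aQ(w)\equiv\alpha\ (d),\qquad Q(w,w'')\equiv\beta\ (d),\qquad a\mid Q(w'').
\end{align*}
At most $\tau(a)$ values of $k$ contribute, since $(Q(w),d)=1$ and $(a,2D)=1$.

Let $\vartheta_a(w)$ be the inner sum in \eqref{Sam} with $\varrho(w)$ deleted. The deletion changes it by $O(\tau(a)|h|/a)$, which is negligible if $a>X^{1/200}$. Suppose that $a=ft$ with $t$ square-free and $(f,t)=1$. A prime $p\mid t$ divides $Q(w'+kw)$ exactly when $p$ is split and $w'+kw$ is a zero of one of the two linear factors of $Q$ modulo $p$. By the Chinese remainder theorem,
\begin{align}\label{theta}
\vartheta_a(w)=\Psi_{a,t}(w,w')\sum_{\ell}1_{(\ell(w),t)=1}\,e_t\big(-h\overline{fd}\,\ell(w')\overline{\ell(w)}\big).
\end{align}
Here $\ell$ runs over at most $\tau(t)$ linear factors of $Q$ modulo $t$, and $\Psi_{a,t}$ has period $fd$ and is bounded by $\tau(f)$.

\emph{Type I sums.} We show that for $A\ll X^{11/20}$ and any intervals $I_a\subseteq[1,2X/A]$,
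\begin{align*}
\sum_{a\sim A}\Big|\sum_{m\in I_a}S(am)\Big|\ll X^{1-2\delta}.
\end{align*}
For $A\leq X^{1/200}$ this follows from \eqref{Sam} and Lemma \ref{small} with $N=ad$. For larger $A$, let $f$ be the square-full part of $a$. The terms with $f>X^\kappa$ contribute $O(X^{1-\kappa/2+\epsilon})$ trivially. For the others we have $X^{1/200-\kappa}\leq t\leq(X/A)^{5/4}$. By \eqref{theta} and Lemma \ref{large} they contribute
\begin{align*}
\ll X^{1+4\kappa+5\delta-(1/200-\kappa)/900+\epsilon}\ll X^{1-\kappa}.
\end{align*}

\emph{Type II sums.} We show that for $X^{1/100}\leq A\leq X^{7/20}$ and $\xi_a,\zeta_m\ll X^\epsilon$,
\begin{align*}
\sum_{a\sim A}\ \sum_{X<am\leq X'}\xi_a\zeta_mS(am)\ll X^{1-2\delta}.
\end{align*}
Insert \eqref{Sam}, delete $\varrho(w)$, and apply Cauchy-Schwarz in $w$. With $M=2X/A$, the square of the contribution of each $Q_j$ is
\begin{align}\label{cs}
\ll X^\epsilon M\sum_{a_1,a_2\sim A}\Big|\sum_{w\in\RR}\vartheta_{a_1}(w)\overline{\vartheta_{a_2}(w)}\Big|,
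\end{align}
where the interval defining $\RR$ depends on $a_1,a_2$. Write $a_1a_2=ft$, where $f$ is the square-full part. There are $O(A^2X^{-\kappa/2+\epsilon})$ pairs with $f>X^\kappa$, and we bound these trivially.

For the other pairs apply \eqref{theta} to $a_i$ with $t_i=(a_i,t)$. The $t_i$ are coprime with product $t$. So the sum over $w$ is a combination of $O(X^\epsilon)$ sums as in Lemma \ref{large}, with modulus $t$, period $fd$, and a frequency $h'$ satisfying $(h',t)=(h,t)$. We have $X^{1/50-\kappa}\leq t\ll X^{7/10}$ and $M\geq X^{13/20}$, so the lemma applies and gives $O(MX^{-\kappa})$. Hence \eqref{cs} is $O(X^{2-\kappa/2+\epsilon})$, which suffices.

Finally, by Heath-Brown's identity \cite{HB} the sum in the proposition is a combination of $O(\log^6X)$ sums over $n=n_1\cdots n_6$ with $n_i\sim N_i$. The coefficient of each variable is $O(\log X)$, and equals $1$ or $\log n_i$ if $N_i>(2X)^{1/3}$. If some $N_i$ lies in $[X^{1/100},X^{7/20}]$, we have a Type II sum. Otherwise at most two of the $N_i$ exceed $X^{1/100}$, so one of them is $\gg X^{19/40}$. After partial summation we then have a Type I sum. \qed

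\section{Counting forms in residue classes}\label{countsec}

Let $\Omega\geq0$ be a fixed smooth compactly supported function on $\R^3$, and let $v$ be a fixed primitive vector such that $Q(v)>0$ for all real forms $Q$ in the support of $\Omega$. Let $\omega$ be the integral of $\Omega$ over the cone $B^2=AC$ with respect to the $\SL_2(\R)$-invariant measure $dA\,dB/|A|$.

For square-free $d$ coprime to $2D$, let $\QQ(d)$ be the set of solutions of $B^2-AC\equiv D\ (d)$. The group $\SL_2(\Z/d\Z)$ acts transitively on $\QQ(d)$. Let $\QQ_v(d)$ be the subset on which $(Q(v),d)=1$. Put
\begin{align*}
E(X,q):=\max_{y\leq X\log X}\ \max_{(\alpha,q)=1}\Big|\sum_{n\leq y,\ n\equiv\alpha\,(q)}\Lambda(n)-\frac{y}{\phi(q)}\Big|.
\end{align*}

\begin{prop}\label{count}
Let $\delta_1=\delta/5$. There is a constant $c_0>0$ depending only on $D$ such that the following holds. For all square-free $d\leq X^{\delta_1}$ coprime to $2D$ and all $\Psi:\QQ(d)\to[0,1]$,
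\begin{align}\label{count1}
\sum_{Q\in\QQ}\Omega(Q/X)\Psi(Q)&=c_0\omega X\,\E_{\QQ(d)}\Psi+O(X^{1-2\delta_1}),\\
\label{count2}
\sum_{Q\in\QQ}\Omega(Q/X)\Psi(Q)\Lambda(Q(v))&=\big(\omega X+O(dE(X,4|D|d))\big)\,\E_{\QQ_v(d)}\Psi+O(X^{1-2\delta_1}).
\end{align}
The implied constants may depend on $\Omega$ and $v$.
\end{prop}

\begin{proof}
After a change of basis we may assume that $v=(1,0)$, so that $A\asymp X$ and $B\ll X$. With a negligible error we replace $\Omega(Q/X)$ by $\psi(A/X,B/A)$, where $\psi(u,t)=\Omega(u,ut,ut^2)$. This function is smooth and compactly supported in $(0,\infty)\times\R$, and its integral is $\omega$. Let $\widehat\psi$ denote its Fourier transform in the second variable.

For \eqref{count1}, use Lemma \ref{param} and apply Poisson summation to $k$ in each class modulo $d$. This gives
\begin{align*}
\sum_j\sum_{h\in\Z}\frac1d\sum_{w\in\CC}\widehat\psi\Big(\frac{Q_j(w)}X,\frac hd\Big)\sum_{k\ (d)}\Psi\big(Q_j\circ(w,w'+kw)\big)\,e_d\big(h(\varrho(w)+k)\big).
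\end{align*}
By Lemma \ref{small} and partial summation, the terms $h\neq0$ contribute $O(d^3X^{24/25})$. For $h=0$, M\"obius inversion shows that the vectors $w$ are evenly distributed among the primitive classes modulo $d$, with an error $O(X^{1/2}\log X)$ in each class. So $\Psi$ is averaged over $\SL_2(\Z/d\Z)$, and hence over $\QQ(d)$. We obtain \eqref{count1} with
\begin{align*}
c_0=\frac6{\pi^2}\sum_j\mathrm{area}\{0\leq y\leq x:\ Q_j(x,y)\leq1\}.
\end{align*}

For \eqref{count2}, put $d'=4|D|d$. The forms in which $A$ is a proper prime power contribute $O(X^{1/2+\epsilon})$, so we may assume that $(A,d')=1$. Then the classes $(\alpha,\beta)$ of $(A,B)$ modulo $d'$ determine $Q$ modulo $d$, and they cover $\QQ_v(d)$ evenly. Poisson summation in $B$ modulo $Ad'$ gives
\begin{align*}
\frac1{d'}\sum_{\alpha,\beta}\Psi(\alpha,\beta)\sum_{h\in\Z}\sum_A\Lambda(A)\,\widehat\psi\Big(\frac AX,\frac h{d'}\Big)S(A),
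\end{align*}
where $S$ is as in Proposition \ref{roots}, with modulus $d'$. The terms $|h|>X^{\delta/2}$ are negligible. By that proposition the other terms with $h\neq0$ contribute $O(d^2X^{1-\delta})$. For $h=0$ and a prime $A\equiv\alpha\ (d')$ we have $S(A)=1+\chi(\alpha)$, and
\begin{align*}
\sum_{A\equiv\alpha\,(d')}\Lambda(A)\widehat\psi(A/X,0)=\frac{\omega X}{\phi(d')}+O(E(X,d')).
\end{align*}
The contribution of $\chi(\alpha)$ to the main term vanishes, since $\Psi$ has period $d$ and $(d,4D)=1$.
\end{proof}

\section{Maynard-Tao sieve for binary quadratic forms}\label{maysec}

We say that a tuple $v_1,\dots,v_K$ of primitive, pairwise non-proportional vectors is \emph{admissible} if their second coordinates lie in some interval $(Y,2Y]$, and if for every odd prime $p$ they miss at least two points of $\PP^1(\FF_p)$. The next proposition contains all that we shall use about the set $\EE$.

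\begin{prop}\label{sieve}
There is a constant $C\geq1$, depending only on $D$, with the following property. Let $m\geq1$, let $K$ be sufficiently large in terms of $m$, and put $\rho=m/K$. Then for every admissible tuple $v_1,\dots,v_K$ there is a random set $S\subseteq\{1,\dots,K\}$ such that
\begin{enumerate}
\item[(i)] $|\det(v_i,v_j)|\notin\EE$ whenever $i,j\in S$;
\item[(ii)] $\Prob(i\in S)\geq\rho/C$ for every $i$;
\item[(iii)] $\Prob(I\subseteq S)\leq(Ck\rho)^k$ for every set $I$ of $k\geq1$ indices.
\end{enumerate}
\end{prop}

Fix the tuple, and write $v_i=(a_i,b_i)$. Choose $\Omega$ positive at the form $y^2$, with support so small that $Q(v_i)/b_i^2\in[0.95,1.05]$ on it for all $i$. Then $\omega>0$.

Let $z$ be a fixed number which is large in terms of $K$ and exceeds all $|\det(v_i,v_j)|$. Let $W$ be the product of the split primes up to $z$. For split $p$, every form in $\QQ(p)$ has two zeros in $\PP^1(\FF_p)$, and every pair of distinct points is the zero set of exactly two forms. Hence $|\QQ(p)|=p(p+1)$ and $|\QQ_v(p)|=p(p-1)$. By admissibility there is a $Q_0\in\QQ(W)$ with $(Q_0(v_i),W)=1$ for all $i$. We write $\sum^*$ for a sum over $Q\in\QQ$ with $Q\equiv Q_0\ (W)$, weighted by $\Omega(Q/X)$.

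Put $\theta=\delta_1/5$. Let $F$ be a real smooth compactly supported function on $\R^K$ which vanishes at the points of $[0,\infty)^K$ with $\sum t_i>2\theta$. Define
\begin{align*}
\lambda_F(Q):=\sum_{d_i\mid Q(v_i)}\mu(d_1)\cdots\mu(d_K)\,F\Big(\frac{\log d_1}{\log X},\dots,\frac{\log d_K}{\log X}\Big),
\end{align*}
where the $d_i$ are composed of split primes greater than $z$. By comparison with $\zeta(s)L(s,\chi)$, the product $Z(s)=\prod(1-p^{-s})^{-2}$ over these primes has a simple pole at $s=1$, with residue
\begin{align}\label{res}
r\asymp\prod_{p\mid W}\frac{p-1}{p+1}.
\end{align}
The constants in \eqref{res} depend only on $D$.

\begin{lemma}\label{asymp}
There are $\Sing_0,\Sing_1\in[1/2,2]$, independent of $F$ and $X$, such that as $X\to\infty$
\begin{align*}
\sideset{}{^*}\sum\lambda_F(Q)^2&=\big(\Sing_0I(F)+o(1)\big)\frac{c_0\omega X}{(r\log X)^K}\prod_{p\mid W}\frac1{p(p+1)},\\
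\sideset{}{^*}\sum_{Q(v_1)\ \mathrm{prime}}\lambda_F(Q)^2&=\big(\Sing_1J(F)+o(1)\big)\frac{r\omega X}{(r\log X)^K}\prod_{p\mid W}\frac1{p(p-1)},
\end{align*}
where
\begin{align*}
I(F)=\int_{[0,\infty)^K}(\partial_1\cdots\partial_KF)^2,\qquad J(F)=\int_{[0,\infty)^{K-1}}\big(\partial_2\cdots\partial_KF(0,\cdot)\big)^2.
\end{align*}
The analogous formula holds for each $v_i$.
\end{lemma}

\begin{proof}
Expand the square and apply Proposition \ref{count} with the modulus $d=W[d_1,d_1',\dots,d_K,d_K']\leq WX^{4\theta}$. In the second sum only $d_1=d_1'=1$ occurs, and we may replace the condition that $Q(v_1)$ is prime by the weight $\Lambda(Q(v_1))/\log X$.

For split $p>z$ the $v_i$ are distinct points of $\PP^1(\FF_p)$. The proportion of forms vanishing at one given $v_i$ is $2/(p+1)$ in $\QQ(p)$, and it is $2/p$ in $\QQ_{v_1}(p)$ if $i\neq1$. For two or more given vectors the proportion is at most $2/(p(p-1))$. Thus $d\,\E\Psi\ll\tau(d)$ in \eqref{count2}. Each $d$ occurs at most $\tau(d)^{2K}$ times. So the error terms sum to $O(X\log^{-A}X)$ for every $A$, by Cauchy-Schwarz and the Bombieri-Vinogradov Theorem.

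We evaluate the main terms by the method of \cite[Lemma 4.1]{Po}. Write
\begin{align*}
F(t)=\int_{\R^K}\widetilde F(\xi)\exp\Big(-\sum_j(1+i\xi_j)t_j\Big)d\xi
\end{align*}
with $\widetilde F$ rapidly decreasing, and put $s_j=(1+i\xi_j)/\log X$. In the first sum, the sum of the densities over the $d_j,d_j'$ is the integral of $\widetilde F(\xi)\widetilde F(\xi')$ against
\begin{multline*}
\prod_{\substack{p>z\\ \chi(p)=1}}\Big(1-\frac2p\sum_j\big(p^{-s_j}+p^{-s_j'}-p^{-s_j-s_j'}\big)+O_K(p^{-2})\Big)\\
=H(s,s')\prod_j\frac{Z(1+s_j+s_j')}{Z(1+s_j)Z(1+s_j')}.
\end{multline*}
Here $H$ is continuous and equal to $1+O_K(1/z)$ when all real parts are non-negative. The whole product is $O(\log^{O(K)}X)$, so we may restrict to $|\xi|,|\xi'|\leq\log^{1/2}X$. In this range it equals
\begin{align*}
\frac{H(0,0)+o(1)}{(r\log X)^K}\prod_j\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'}.
\end{align*}
Writing $1/u=\int_0^\infty e^{-ut}dt$, we see that the last product integrates to $I(F)$. The second sum is treated in the same way, with $K-1$ variables.
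\end{proof}

\emph{Proof of Proposition \ref{sieve}.}
There is a smooth $g_0\geq0$, compactly supported in $(0,\infty)$, with
\begin{align*}
\int g_0^2=1,\qquad\Big(\int g_0\Big)^2=m,\qquad\int tg_0(t)^2dt\leq\theta/8.
\end{align*}
Indeed, the ratio $(\int g_0)^2/\int tg_0^2$ is arbitrarily large for smooth approximations to $1/t$ on a long interval $[1,T]$. This ratio is unchanged when $g_0(t)$ is replaced by $c_1g_0(c_2t)$, and we choose $c_1,c_2$ to satisfy the first two conditions.

Put $g(t)=K^{1/2}g_0(Kt)$, so that $\int g^2=1$ and $(\int g)^2=\rho$. For large $K$ the support of $g$ lies in $(0,\theta/4]$. Following \cite{May}, let
\begin{align*}
f(t)=\varphi\Big(\sum t_i\Big)\prod g(t_i),\qquad F(t)=\int_{u_i\geq t_i}f(u)\,du,
\end{align*}
where $0\leq\varphi\leq1$ is smooth, equals $1$ on $[0,\theta/2]$, and vanishes on $[\theta,\infty)$. We cut $F$ off smoothly outside $[0,\infty)^K$. Under the probability density $\prod g(t_i)^2$ the mean of $\sum t_i$ is at most $\theta/8$. So $t_2+\dots+t_K\leq\theta/4$ with probability at least $1/2$, which gives
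\begin{align*}
1/2\leq I(F)\leq1,\qquad J(F)\geq\rho/2.
\end{align*}

Choose $Q\equiv Q_0\ (W)$ at random with probability proportional to $\Omega(Q/X)\lambda_F(Q)^2$, and let $S_X=\{i:\ Q(v_i)\text{ is prime}\}$. By Lemma \ref{asymp} and \eqref{res}, for large $X$ we have $\Prob(i\in S_X)\gg\rho$, with a constant depending only on $D$.

Next let $I=\{1,\dots,k\}$, say. Take a smooth compactly supported $G$ with $G(0)=1$, vanishing on $[\theta/k,\infty)$, such that $\int_0^\infty G'^2\leq2k/\theta$. Put
\begin{align*}
F^*(t)=G(t_1)\cdots G(t_k)F(0,\dots,0,t_{k+1},\dots,t_K).
\end{align*}
If $Q(v_1),\dots,Q(v_k)$ are all prime, then $\lambda_F(Q)=\lambda_{F^*}(Q)$. (For $k=2$ this device is used in \cite{BFM}.) Since $I(F^*)\leq(2k\rho/\theta)^k$, Lemma \ref{asymp} gives
\begin{align*}
\Prob(I\subseteq S_X)\leq2(2k\rho/\theta)^k+o(1).
\end{align*}

Let the law of $S$ be a limit point of the laws of $S_X$ as $X\to\infty$. Then (ii) and (iii) hold. Suppose that distinct $i,j$ both lie in $S$ with positive probability. Then for arbitrarily large $X$ there is a form $Q$ such that $Q(v_i)$ and $Q(v_j)$ are primes $\asymp X$, with ratio strictly between $1/5$ and $5$. Put $h=|\det(v_i,v_j)|$. The equation $n^2-p^2=Dh^2$ has only finitely many solutions, so for large $X$ the two primes are distinct. By \eqref{gram} we get $h\notin\EE$. Since $0\notin\EE$, this proves (i). \qed

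\section{A lower bound for pairs with prescribed determinant}\label{mixsec}

Let $M$ be a positive integer, $N$ a multiple of $M^5$, and $W$ an odd square-free integer. Let $\BB$ be the set of primes in $(Y,2Y]$, where $Y>MW$, and let $L$ be a multiple of $M^2W$. For real $\xi$ we call
\begin{align*}
V=\{(u,b)\in\Z\times\BB:\ \xi\leq u/b<\xi+L,\ (u,W)=1\}
\end{align*}
a \emph{box}. It carries the probability measure $\mu$ under which $b$ is uniform in $\BB$, and $u$ is uniform given $b$. Thus, with $n=|\BB|$ and $\varpi=\phi(W)/W$, the point $(u,b)$ has mass $1/(n\varpi bL)$. Norms of functions on $V$ are those of $L^2(\mu)$. Define
\begin{align*}
\lab(u,b)&:=\big(u\overline b\bmod M,\ \lfloor M(u/b-\xi)/L\rfloor\big),\\
\typ(u,b)&:=\big(b\bmod N,\ \lfloor Nb/Y\rfloor\big).
\end{align*}
Since $M^2W\mid L$, the label is independent of $b$, and it is uniformly distributed on a set of at most $M^2$ values.

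\begin{prop}\label{mix}
For any $\Gamma\geq1$ and $\eta>0$ there is an $M=M(\Gamma,\eta)$ such that the following holds for all $N,W$ as above, all sufficiently large $Y$, and all $L$ which are sufficiently large in terms of $Y$, uniformly in $\xi$.

Let $\HH$ be a set of at least $\eta Y^2L$ integers in $[1,Y^2L/2]$. Let $F:V\to[0,\infty)$ satisfy
\begin{align}\label{hyp}
\int F\,d\mu\geq\frac1\Gamma,\qquad\|F\|\leq\Gamma,\qquad\big\|\E[F\mid\typ,\lab]-\E[F\mid\typ]\big\|\leq\frac1{100\Gamma^3}.
\end{align}
Then $\II(F,F)\geq\eta/(50\Gamma^2)$, where
\begin{align*}
\II(F,G):=\iint F(v)G(v')1_\HH(\det(v,v'))\,d\mu(v)\,d\mu(v').
\end{align*}
\end{prop}

It will be essential that $M$ does not depend on $W$, and that the last bound in \eqref{hyp} does not depend on $\eta$. We first show that $\II$ only sees $b$ and the label.

\begin{lemma}\label{minor}
Let $M=P_0!$, and let $G,H$ be real functions on $V$ with $\E[H\mid b,\lab]=0$. If $Y$ is large in terms of $P_0$ and $W$, and $L$ is large in terms of $Y$, then
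\begin{align*}
|\II(H,G)|+|\II(G,H)|\ll P_0^{-1/10}\|G\|\|H\|
\end{align*}
with an absolute implied constant.
\end{lemma}

\begin{proof}
The two terms are handled in the same way, so consider the first. Put $G_b(u)=G(u,b)/(\varpi bL)$, extended by zero, and
\begin{align*}
\widehat G_b(\theta)=\sum_uG_b(u)e(\theta u),\qquad\sigma_G(\theta)=\frac{YL}n\sum_{b\in\BB}|\widehat G_b(\theta)|^2.
\end{align*}
Then $\sigma_G$ is an even non-negative trigonometric polynomial of degree less than $2YL$, and $\int_0^1\sigma_G\leq\|G\|^2/\varpi$. We use the same notation for $H$.

The pairs with $b=b'$ contribute at most $\|G\|\|H\|/n$ to $\II(H,G)$. The rest is four times the average, over all partitions $\BB=\BB_1\cup\BB_2$, of
\begin{align*}
\II':=\int_0^1\Big(\sum_{h\in\HH}e(-\alpha h)\Big)\frac1{n^2}\sum_{b\in\BB_1,\,b'\in\BB_2}\widehat H_b(\alpha b')\widehat G_{b'}(-\alpha b)\,d\alpha.
\end{align*}
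Apply Cauchy-Schwarz in $\alpha$ and then in $(b,b')$. Since the elements of $\BB_1$ are coprime to those of $\BB_2$, we obtain
\begin{align*}
|\II'|^2&\leq\frac1{Ln^2}\sum_{b\in\BB_1,\,b'\in\BB_2}\int_0^1\sigma_H(\alpha b')\sigma_G(\alpha b)\,d\alpha\\
&=\frac1L\sum_{|t|<2L}\Big(\frac1n\sum_{b\in\BB_1}\widehat\sigma_H(bt)\Big)\Big(\frac1n\sum_{b'\in\BB_2}\widehat\sigma_G(b't)\Big),
\end{align*}
where $\widehat\sigma(s)=\int_0^1\sigma(\theta)e(s\theta)d\theta$. By Cauchy-Schwarz in $t$ and Minkowski's inequality,
\begin{align}\label{Xi}
|\II'|^2\ll\int_0^1\sigma_H\Xi\int_0^1\sigma_G\Xi,\qquad\Xi(\theta)^2:=\frac1{n^2}\sum_{b,b'\in\BB}\min\Big(1,\frac1{L\|\theta(b-b')\|_{\R/\Z}}\Big).
\end{align}

Let $\MM(P)$ be the set of $\theta\in\R/\Z$ within $P/(YL)$ of a fraction with denominator at most $P$. We claim that for $1\leq P\leq Y^{1/2}$,
\begin{align}\label{two}
\Xi(\theta)\ll P^{-1/4}\quad\text{for }\theta\notin\MM(P),\qquad\qquad\int_{\MM(P)}\sigma_G\ll\|G\|^2\log2P.
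\end{align}

For the first bound, it is enough to show that a proportion $O(P^{-1/2})$ of the pairs $b\neq b'$ satisfy $\|\theta(b-b')\|_{\R/\Z}\leq P^{1/2}/L$. Each such pair gives a reduced fraction $a/q$ with $q\mid b-b'$ and $|\theta-a/q|\leq P^{1/2}/(L|b-b'|)$. As $L$ is large, this fraction is the same for all the pairs. Since $\theta\notin\MM(P)$, either $q>P$, or all the pairs have $|b-b'|<YP^{-1/2}$. In both cases the claim follows from the Brun-Titchmarsh inequality, or from the trivial bound if $q>Y^{1/2}$.

For the second bound, put $g=\lfloor P\rfloor!$. On $\MM(P)$ we have $|W^{-1}\sum_{j=1}^We(\theta gj)|\geq1/2$, since $L$ is large. For any $u$, the proportion of $j\leq W$ with $(u+gj,W)=1$ is at most $\varpi g/\phi(g)$. By Parseval and Cauchy-Schwarz,
\begin{align*}
\int_{\MM(P)}|\widehat G_b|^2\ll\sum_u\Big|\frac1W\sum_{j=1}^WG_b(u+gj)\Big|^2\leq\frac{\varpi g}{\phi(g)}\sum_uG_b(u)^2\ll\frac{\log2P}{YL}\,\E[G^2\mid b].
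\end{align*}
This proves \eqref{two}.

We now sum \eqref{two} over dyadic values of $P$. The set outside the last $\MM(P)$ contributes $O(Y^{-1/8}\|G\|^2/\varpi)$, which is negligible for large $Y$. We get
\begin{align*}
\int_0^1\sigma_G\Xi\ll\|G\|^2,\qquad\int_{\theta\notin\MM(P_0)}\sigma_H\Xi\ll P_0^{-1/5}\|H\|^2.
\end{align*}
Finally, let $\theta\in\MM(P_0)$. Then $e(\theta u)$ varies by $O(P_0/M)$ when $b$ and the label are fixed. By our assumption on $H$ this gives $\widehat H_b(\theta)\ll(P_0/M)\E[|H|\mid b]$. The measure of $\MM(P_0)$ is $O(P_0^3/(YL))$, so $\int_{\MM(P_0)}\sigma_H\ll P_0^5M^{-2}\|H\|^2$. The lemma now follows from \eqref{Xi}.
\end{proof}

\emph{Proof of Proposition \ref{mix}.}
Let $M=P_0!$ with $P_0$ large in terms of $\Gamma$ and $\eta$. Put
\begin{align*}
F_1=\E[F\mid b,\lab],\qquad F_2=\E[F\mid\typ,\lab],\qquad F_3=\E[F\mid\typ].
\end{align*}
By Lemma \ref{minor},
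\begin{align}\label{red}
\II(F,F)=\II(F_1,F_1)+O(P_0^{-1/10}\Gamma^2).
\end{align}

If $G$ is a function of $b$ and the label, and $x\in\Z/MW\Z$, $y\in\R$, we let $G(b,x,y)$ be its value at the label $(x\bmod M,\lfloor My\rfloor)$. We take this to be zero unless $(x,W)=1$ and $0\leq y<1$. Then $\|G\|^2=\varpi^{-1}\E_{b,x}\int G^2dy$. For $h\in\HH$ define
\begin{align*}
T_h(G,G'):=\frac1{\varpi^2}\,\E_{b,b'\in\BB}\,\frac{Y^2}{bb'}\,\E_x\int_\R G(b,x,y)\,G'\Big(b',x-h\overline{bb'},y-\frac h{bb'L}\Big)dy.
\end{align*}

For $b\neq b'$ the solutions of $ub'-u'b=h$ are $(u_0+bt,u_0'+b't)$ with $t\in\Z$. For these we have $u/b=u_0/b+t$ and $u'/b'=u/b-h/(bb')$, both in $\R$ and modulo $MW$. Prescribing the two labels restricts $t$ to an interval and to a union of classes modulo $MW$, so we can count the $t$ with an error $O(MW)$. The pairs $b=b'$ are negligible. Hence
\begin{align}\label{model}
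\II(F_1,F_1)=\frac1{Y^2L}\sum_{h\in\HH}T_h(F_1,F_1)+O_{M,W}\big(\Gamma^2(n^{-1}+L^{-1})\big).
\end{align}

The proportion of $x$ for which $x$ and $x-h\overline{bb'}$ are both coprime to $W$ is $\varpi^2\Sing(h)$, where
\begin{align*}
\Sing(h)=\prod_{p\mid W}\frac{p(p-2+1_{p\mid h})}{(p-1)^2}\geq\prod_{p>2}\Big(1-\frac1{(p-1)^2}\Big)>\frac12.
\end{align*}
We estimate $T_h(F_1,F_1)$ in three steps.

First, $F_3$ is non-negative and depends only on $b$. Since $Y^2/(bb')\geq1/4$ and $h/(bb'L)\leq1/2$, we have
\begin{align*}
T_h(F_3,F_3)\geq\frac{\Sing(h)}8\Big(\int F\,d\mu\Big)^2\geq\frac{\Sing(h)}{8\Gamma^2}.
\end{align*}

Second, fix $b$ and an $x$ coprime to $W$. By the Prime Number Theorem for arithmetic progressions, the proportion of $b'$ with $(x-h\overline{bb'},W)=1$ tends to $\varpi\Sing(h)$ as $Y\to\infty$. The same holds with the roles of the two points reversed. By Cauchy-Schwarz, $|T_h(G,G')|\leq2\Sing(h)\|G\|\|G'\|$ for large $Y$. So by \eqref{hyp},
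\begin{align*}
|T_h(F_2,F_2)-T_h(F_3,F_3)|\leq4\Sing(h)\Gamma\|F_2-F_3\|\leq\frac{\Sing(h)}{25\Gamma^2}.
\end{align*}

Third, consider the weight in $T_h$ of a pair of labels with second entries $i,i'$. It is the product of
\begin{align*}
\frac{Y^2}{bb'M}\max\Big(0,1-\Big|\frac{Mh}{bb'L}-i+i'\Big|\Big)
\end{align*}
and a factor which is at most $\Sing(h)$ and depends on $b,b'$ only modulo $M$. This weight changes by $O(\Sing(h)/N)$ when $b$ and $b'$ vary within their types. There are at most $M^2$ labels, and they are equally likely. Hence
\begin{align*}
T_h(F_1,F_1)=T_h(F_2,F_2)+O(\Sing(h)\Gamma^2M^4/N).
\end{align*}

Since $N\geq M^5$ and $M$ is large, the three steps give $T_h(F_1,F_1)\geq0.08\,\Sing(h)/\Gamma^2\geq1/(25\Gamma^2)$. The proposition follows from \eqref{red} and \eqref{model}. \qed

\section{Proof of Theorem \ref{main}}\label{mainsec}

We need the weak regularity lemma of Frieze and Kannan \cite{FK}, in the following standard form.

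\begin{lemma}\label{reg}
Let $(V,\mu)$ be a finite probability space, $\Phi:V^2\to[0,1]$, and $\gamma>0$. Every partition of $V$ into $n_0$ parts has a refinement $\UU$ with at most $n_04^{1/\gamma^2}$ parts such that
\begin{align*}
\Big|\iint_{U\times U'}(\Phi_\UU-\Phi)\,d\mu\,d\mu\Big|\leq\gamma\qquad\text{for all }U,U'\subseteq V.
\end{align*}
Here $\Phi_\UU$ is obtained by averaging $\Phi$ over each product of two parts.
\end{lemma}

Suppose that Theorem \ref{main} is false. Then for every $q\geq1$ we have
\begin{align*}
\eta(q):=\frac14\limsup_{H\to\infty}\frac1H|\{h\leq H:\ qh\in\EE\}|>0.
\end{align*}

\subsection{Choice of parameters}
Let $C$ be as in Proposition \ref{sieve}, and put $c=1/(144C^4)$. We choose the parameters in the following order.

\begin{enumerate}
\item Take $\Gamma\geq4C$ with $9C^2/\Gamma^2\leq c/8$, and then an integer $J$ with
\begin{align}\label{J}
\Big(\frac{144C^2}{cJ}\Big)^{1/2}+\frac\Gamma J\leq\frac1{100\Gamma^3}.
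\end{align}
\item Put $q_1=2$. For $1\leq j\leq J$ put $\eta_j=\eta(q_j)$, $M_j=M(\Gamma,\eta_j)$ and $q_{j+1}=q_jM_j$. Let $N=q_{J+1}^5$ and $\kappa=\min_j\eta_j/(50\Gamma^2)$.
\item Take $k\geq2$ with
\begin{align}\label{k}
3(C\Gamma k)^k\,2^{-\kappa\Gamma^{-2}\binom k2}<c/2.
\end{align}
\item Take an integer $R$ which is large in terms of all of the above, and put $m=R^{J+1}$. Take $R'\geq R$ so large that Proposition \ref{sieve} applies with $K=R^JR'$, and that $K\geq q_{J+1}$. Thus $\rho=R/R'$. Let $W_0$ be the product of the primes up to $K$.
\item Take $Y$ large in terms of all of the above, and let $\BB$ be the set of primes in $(Y,2Y]$.
\item Put $L_{J+1}=W_0$. For $j=J,\dots,1$ in turn, take a large multiple $L_j$ of $M_j^2q_{j+1}L_{j+1}$ such that
\begin{align*}
\HH_j:=\{h\leq Y^2L_j/2:\ q_jh\in\EE\}\qquad\text{satisfies}\qquad|\HH_j|\geq\eta_jY^2L_j.
\end{align*}
By the definition of $\eta_j$ there are arbitrarily large such multiples.
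\end{enumerate}

\subsection{A random admissible tuple}
For $1\leq j\leq J+1$, a \emph{cell of depth $j$} is a set
\begin{align*}
V=\{(a,b)\in\Z\times\BB:\ (a,W_0)=1,\ a\equiv tb\ (q_j),\ sq_jL_j\leq a/b<(s+1)q_jL_j\}
\end{align*}
with $s\in\Z$ and $(t,q_j)=1$. It carries the measure $\mu_V$ under which $b$ is uniform, and $a$ is uniform given $b$. The number of $a$ for a given $b$ is $b$ times a quantity depending only on $j$. Hence for $j\leq J$ a cell of depth $j$ is a disjoint union of cells $V'$ of depth $j+1$, and $\mu_V$ is the average of the $\mu_{V'}$.

A cell of depth $j\leq J$ may be regarded as a box with parameters $M_j$, $N$, $L_j$ and $W=W_0/(W_0,q_j)$. Indeed, we may choose $t$ divisible by $W$ and put $u=(a-tb)/q_j$. Note that $W$ is odd and that
\begin{align}\label{det}
ab'-a'b=q_j(ub'-u'b).
\end{align}
The label is constant on each cell of depth $j+1$ contained in $V$.

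We now build a random tree. Its root carries a fixed cell of depth $1$. A node of depth $j\leq J$ with cell $V$ has $R$ children, and these carry independent uniformly random cells of depth $j+1$ contained in $V$. A node of depth $J+1$ with cell $V$ has $R'$ children, called leaves, and these carry independent vectors with law $\mu_V$. Let $v_1,\dots,v_K$ be the vectors at the leaves.

Their second coordinates are independent and uniform in $\BB$, and given $b$ we have $b\mid a$ with probability $1/b$. So with probability at least $1/2$ the vectors are primitive and pairwise non-proportional. In this case the tuple is admissible: it misses $(1:0)$ and $(0:1)$ modulo each $p\leq K$, and $|\PP^1(\FF_p)|\geq K+2$ for $p>K$. We then choose $S$ by Proposition \ref{sieve}. Otherwise we put $S=\emptyset$.

For a node $\nu$ of depth at most $J+1$, with $n_\nu$ leaves below it, define the random measure
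\begin{align*}
\pi_\nu:=\frac1{\rho n_\nu}\sum_{i\in S,\ i\text{ below }\nu}\delta_{v_i},
\end{align*}
and let $|\pi_\nu|$ be its total mass. We have $\rho n_\nu\geq R$. Part (ii) of Proposition \ref{sieve} gives
\begin{align}\label{first}
\E|\pi_\nu|\geq1/(2C).
\end{align}

\begin{lemma}\label{mom}
Condition on the cell $V$ of the node $\nu$. Then for any $U\subseteq V$ and any $\varphi:V^k\to[0,\infty)$,
\begin{align}\label{mom2}
\E\,\pi_\nu(U)^2&\leq4C^2\mu_V(U)^2+5C^2\mu_V(U)/R,\\
\label{momk}
\E\int\varphi\,d\pi_\nu^k&\leq(Ck)^k\int\varphi\,d\mu_V^k+O_k(\max\varphi/R).
\end{align}
\end{lemma}

\begin{proof}
Expand the left-hand sides as sums over tuples of leaves, and apply part (iii) of Proposition \ref{sieve} conditionally on the whole tree. Every leaf below $\nu$ has law $\mu_V$, and leaves belonging to distinct children of $\nu$ are independent. Such tuples give the first term in each bound.

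In \eqref{mom2}, the pairs of distinct leaves belonging to the same child form a proportion at most $1/R$ of all pairs, so they contribute at most $4C^2\mu_V(U)/R$. The pairs of equal leaves contribute at most $C\mu_V(U)/(\rho n_\nu)$.

In \eqref{momk}, the remaining tuples of distinct leaves form a proportion at most $k^2/R$. The tuples with exactly $k'<k$ distinct leaves contribute $O_k((\rho n_\nu)^{k'-k}\max\varphi)$.
\end{proof}

For a partition $\UU$ of $V$, let $\pi_\nu^\UU$ be the function equal to $\pi_\nu(U)/\mu_V(U)$ on each part $U$. If $\UU$ is determined by $V$ and has at most $R$ parts, then \eqref{mom2} gives
\begin{align}\label{L2}
\E\|\pi_\nu^\UU\|^2\leq9C^2.
\end{align}

\subsection{A depth without bias}
Let $\omega_\nu$ be $\pi_\nu^\UU$ for the partition into types. The type has the same distribution in every cell, so all the $\omega_\nu$ lie in one Hilbert space. If $\nu$ has depth at most $J$, then $\omega_\nu$ is the average of $\omega_{\nu'}$ over the children $\nu'$ of $\nu$. Therefore
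\begin{align*}
\Delta_\nu:=\frac1R\sum_{\nu'}\|\omega_{\nu'}-\omega_\nu\|^2=\frac1R\sum_{\nu'}\|\omega_{\nu'}\|^2-\|\omega_\nu\|^2.
\end{align*}
Average this over the nodes of each depth, and sum over the depths. The sum telescopes. By \eqref{L2} there is a depth $j\leq J$ such that
\begin{align}\label{inc}
\E\Delta_\nu\leq9C^2/J
\end{align}
for a uniformly random node $\nu$ of depth $j$. From now on $\nu$ is this random node and $V$ is its cell.

On $V^2$ put $\Phi(v,v')=1_\EE(|\det(v,v')|)$. For each possible $V$, apply Lemma \ref{reg} with $\gamma=2^{-k^2}$ to the partition by type and label. The resulting partition $\UU$ has at most $R$ parts, as $R$ is large. Let $F=\pi_\nu^\UU$. We claim that
\begin{align}\label{claim}
\Prob\big(F\text{ satisfies \eqref{hyp}}\big)\geq c/2.
\end{align}

By \eqref{first}, \eqref{L2} and the Paley-Zygmund inequality, we have $\int F\,d\mu_V=|\pi_\nu|\geq1/(4C)\geq1/\Gamma$ with probability at least $c$. Let $l\leq M_j^2$ be the number of labels, and let $(1+e_\lambda)R/l$ be the number of children of $\nu$ with label $\lambda$. Each of the three conditions
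\begin{align*}
\|F\|\leq\Gamma,\qquad\Delta_\nu\leq\frac{72C^2}{cJ},\qquad\max_\lambda|e_\lambda|\leq\frac1J
\end{align*}
fails with probability at most $c/8$. This follows from \eqref{L2}, from \eqref{inc}, and from the law of large numbers, respectively.

We have $\E[F\mid\typ]=\omega_\nu$, and on the set with label $\lambda$
\begin{align*}
\E[F\mid\typ,\lab]-\omega_\nu=\frac lR\sum_{\nu'\text{ with label }\lambda}(\omega_{\nu'}-\omega_\nu)+e_\lambda\omega_\nu.
\end{align*}
When the three conditions hold, Cauchy-Schwarz shows that this function has norm at most $(2\Delta_\nu)^{1/2}+\Gamma/J$. Together with \eqref{J} this proves \eqref{claim}.

\subsection{Completion of the proof}
Define the non-negative function
\begin{align*}
\varphi(x_1,\dots,x_k):=\prod_{1\leq i<i'\leq k}\big(1+(\Phi_\UU-\Phi)(x_i,x_{i'})\big)
\end{align*}
on $V^k$. We estimate $\E\int\varphi\,d\pi_\nu^k$ in two ways.

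Expand the product. In any term other than $1$, pick one factor and fix all the variables which do not occur in it. The other factors become functions of one variable bounded by $1$, so the integral of the term against $\mu_V^k$ is at most $4\gamma$ in absolute value. Hence $\int\varphi\,d\mu_V^k\leq2$. As $R$ is large in terms of $k$, \eqref{momk} gives
\begin{align}\label{upper}
\E\int\varphi\,d\pi_\nu^k\leq3(Ck)^k.
\end{align}

Now suppose that $F$ satisfies \eqref{hyp}, so that $1/\Gamma\leq|\pi_\nu|\leq\Gamma$. By \eqref{det} and Proposition \ref{mix}, applied with $\HH=\HH_j$,
\begin{align*}
\iint\Phi_\UU\,d\pi_\nu\,d\pi_\nu=\iint F(v)F(v')\Phi(v,v')\,d\mu_V(v)\,d\mu_V(v')\geq\kappa.
\end{align*}
By part (i) of Proposition \ref{sieve}, $\Phi$ vanishes at all pairs from the support of $\pi_\nu$. Since $1+x\geq2^x$ on $[0,1]$, we have $\log_2\varphi\geq\sum_{i<i'}\Phi_\UU(x_i,x_{i'})$ on the support of $\pi_\nu^k$, where $\log_2$ is the logarithm to base $2$. Jensen's inequality for the probability measure $(\pi_\nu/|\pi_\nu|)^k$ now gives
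\begin{align*}
\int\varphi\,d\pi_\nu^k\geq\Gamma^{-k}\,2^{\kappa\Gamma^{-2}\binom k2}.
\end{align*}
By \eqref{claim} this holds with probability at least $c/2$. Together with \eqref{upper} this contradicts \eqref{k}, and Theorem \ref{main} is proved. \qed

\end{document}
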